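\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quotedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\BB}{\mathbb B}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{\textbf{#1}}}
\title[Singularity models of immersed flows]
{Singularity Models of Immersed Mean-Convex Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

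\begin{document}

\begin{abstract}
We prove that every singularity model of a closed, immersed, mean-convex
mean curvature flow in $\R^{n+1}$, $n\le9$, is either a noncollapsed convex
ancient flow or the product of a plane curve flow with $\R^{n-1}$. The same
holds in higher dimensions under an explicit pinching condition on the
initial hypersurface. Thus, although immersed flows can collapse, ancient
pancakes and collapsed flying wings never model their singularities. As an
application, the type~II limit of an immersed mean-convex surface in $\R^3$
is the bowl soliton or the Grim plane; the corresponding list in higher
dimensions follows from the work of Bamler and Lai. The proof rests on a
local curvature estimate that needs no embeddedness, and on a rigidity
theorem for the eikonal equation governing the edge of a thin double sheet.
\end{abstract}

\maketitle

\section{Introduction}

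\subsection{Background and objectives}
By the convexity estimate of Huisken--Sinestrari \cite{HS99}, blow-up limits
of a closed mean-convex flow have nonnegative second fundamental form.
Local forms of this estimate are due to Langford \cite{Langford23} and Cheng
\cite{Cheng26}, and forms for ancient flows to Langford \cite{Langford17},
Lee--Naff--Zhu \cite{LNZ25} and Cheng \cite{Cheng26}. These results apply to
immersed hypersurfaces. Their purpose is to reduce the analysis of
singularities to a list of convex ancient flows.

Convex ancient flows fall into two classes \cite{Wang11,BLL23,BN24}. Those
that sweep out all of space are noncollapsed. Following work of
Brendle--Choi \cite{BC19}, Angenent--Daskalopoulos--\v Se\v sum \cite{ADS20}
and others, they have been classified by Bamler--Lai \cite{BL25}. The
remaining ones are collapsed and sweep out a slab. This second class is
large. Besides the Grim hyperplane, it contains the ancient pancakes
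\cite{Wang11,BLT21}, the translators known as flying wings or $\Delta$-wings
\cite{Wang11,BLT20,HIMW19}, and the flows out of polytopes \cite{BLT22}. All
of them satisfy $|A|\le H$ and have Euclidean area growth, so a convexity
estimate excludes none of them.

For embedded flows the whole second class is excluded by the noncollapsing
theorems of White \cite{White00,White03}, Sheng--Wang \cite{SW09} and Andrews
\cite{Andrews12}. For immersed flows noncollapsing is false, since the Grim
hyperplane appears when a loop contracts to a cusp \cite{Angenent91}. One is
left with the question of which collapsed flows model singularities. We show
that, for $n\le9$, they all come from plane curves.

\subsection{Singularity models of immersed flows}
Let $X:M^n\times[0,T)\to\R^{n+1}$, $n\ge2$, be a maximal mean curvature flow
of a closed immersed hypersurface. We write $\partial_tX=-H\nu$ and $A=D\nu$,
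denote the principal curvatures by $\kappa_1\le\dots\le\kappa_n$, and assume
throughout that $H>0$.

A \emph{singularity model} is a complete, connected, nonflat flow, defined
for $t\le0$, which is a smooth pointed limit of rescalings
\[
 \lambda_k^{-1}\bigl(X(\cdot,t_k+\lambda_k^2t)-X(p_k,t_k)\bigr),
 \qquad \lambda_k\to0,\quad t_k\uparrow T .
\]
The base points are arbitrary, and the limit need not have bounded curvature.
A flow is \emph{convex} if its slices are embedded as the boundaries of open
convex sets $\Omega_t$. It is \emph{noncollapsed} if the product of $H$ and
the inscribed radius has a positive lower bound. The closest earlier result
is the following.

\begin{quotedtheorem}[Bourni--Langford--Lynch {\cite[Corollary~1.5]{BLL23}}]
If $\kappa_1+\dots+\kappa_{n-1}>0$ at $t=0$, then every proper singularity
model is convex and noncollapsed.
\end{quotedtheorem}

For surfaces this hypothesis means convexity. It is used to rule out the Grim
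hyperplane, which occurs as a limit of every collapsed convex ancient flow.
Under mean convexity alone the Grim hyperplane does occur, so a different
argument is needed. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $X:M^n\times[0,T)\to\R^{n+1}$, $n\ge2$, be a closed immersed mean
curvature flow with $H>0$. If $n\ge10$, assume in addition that
\begin{equation}\label{eq:highdim}
 \kappa_1>-\frac{8}{n-9}\,H\qquad\text{at }t=0 .
\end{equation}
Then every singularity model is either
\begin{enumerate}
\item[(i)] a noncollapsed convex ancient flow, or
\item[(ii)] a product $\Gamma_t\times\R^{n-1}$, where $\Gamma_t$ is an
immersed, locally convex, ancient curve shortening flow in a plane.
\end{enumerate}
\end{theorem}

At a type~II singularity, Hamilton's rescaling procedure produces a
singularity model that moves by translation \cite[Section~4]{HS99}. We call
it a \emph{type~II limit}. Combining Theorem~\ref{thm:main} with \cite{BL25},
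we obtain the following lists.

\begin{corollary}\label{cor:list}
Under the hypotheses of Theorem~\ref{thm:main}, a singularity model that is
not of the form \textup{(ii)} is, up to a Euclidean factor, a round shrinking
sphere, an ancient oval, a bowl soliton, or one of the entire translators of
Hoffman--Ilmanen--Mart\'in--White. Every type~II limit belongs to one of the
last two families or is a Grim hyperplane.
\end{corollary}

\begin{corollary}\label{cor:surfaces}
Every singularity model of a closed immersed mean-convex surface in $\R^3$ is
a round shrinking sphere, a bowl soliton, or a product $\Gamma_t\times\R$.
Every type~II limit is a bowl soliton or a Grim plane.
\end{corollary}

\begin{remark}
We do not determine which curves $\Gamma_t$ occur in (ii). Nor do we know
whether \eqref{eq:highdim} can be removed. This condition is used once, in a
second variation argument, and Remark~\ref{rem:nine} shows that this argument
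fails without it for $n\ge10$.
\end{remark}

\subsection{A local curvature estimate without embeddedness}
For embedded flows, the estimate of Haslhofer--Kleiner \cite{HK17} bounds the
curvature in a parabolic ball of radius comparable to $1/H(p,t_0)$. Such a
bound fails on the Grim hyperplane. We show that it holds for immersed flows,
in every dimension, after a time lag.

\begin{theorem}\label{thm:curvature}
Let $X$ be a closed immersed mean curvature flow with $H>0$. For every
$\Lambda\ge1$ there is $\epsilon>0$, depending on $\Lambda$ and $X$, with the
following property. If $t_0\ge T/2$ and $0<\rho\le\epsilon/H(p,t_0)$, then for
\[
 t_0-\Lambda\rho^2\le t\le t_0-\Lambda^{-1}\rho^2
\]
the flow contains a sheet which is the graph of a function $u$ over the ball
of radius $\Lambda\rho$ in the tangent plane at $(p,t_0)$, and
\[
 \rho^{-1}|u|+|Du|+\rho|D^2u|\le\Lambda^{-1}.
\]
\end{theorem}

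Section~\ref{sec:prelim} contains background material and an exterior ball
property for immersed flows. Theorem~\ref{thm:curvature} is proved in
Section~\ref{sec:curvature}. In Section~\ref{sec:edge} we study the edge of a
thin double sheet. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:main}, and the two corollaries in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

By the maximum principle, there are positive constants $h_0,L,\gamma$ such
that
\begin{equation}\label{eq:basic}
 H\ge h_0,\qquad |A|\le LH,\qquad \kappa_1\ge-\gamma H
 \qquad\text{on }M\times[0,T).
\end{equation}
Under the hypotheses of Theorem~\ref{thm:main} we may take $(n-9)\gamma<8$.
Points of $\R^{n+1}$ are written as $(x,y)\in\R^n\times\R$, and $B_\rho(x)$
denotes a \emph{closed} ball in $\R^n$, with $B_\rho=B_\rho(0)$.

Graphical solutions satisfy $u_t=a^{ij}u_{ij}$, where
$a^{ij}=\delta_{ij}-u_iu_j/(1+|Du|^2)$. If $|Du|\le1$ on
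$B_\rho\times[-\rho^2,0]$, then the standard interior estimates give
\begin{equation}\label{eq:interior}
 \rho|Du|+\rho^2|u_t|\le C(n)\operatorname{osc}u
 \qquad\text{on }B_{\rho/2}\times[-\rho^2/4,0].
\end{equation}
We shall use the following facts about convex flows.

\begin{proposition}\label{prop:convex}
Let $\{\partial\Omega_t\}_{t\le0}$ be a convex ancient flow with $H>0$.
\begin{enumerate}
\item[(a)] \cite[Theorems~1.2 and~1.3]{BLL23} Either the flow is
noncollapsed, or $\bigcup_t\Omega_t$ is a slab.
\item[(b)] \cite[Proposition~3.2]{BLL23} The arrival time
$Y\mapsto\sup\{t\le0:Y\in\Omega_t\}$ is concave.
\end{enumerate}
\end{proposition}

The ancient pancake of \cite{BLT21} is a compact, convex, rotationally
symmetric flow in $\{|y|<\pi/2\}$ that shrinks to the origin at time $0$. Its
horizontal radius is $|t|+(n-1)\log|t|+O(1)$ as $t\to-\infty$. By scaling, a
pancake of radius $\varrho\ge2$ in a slab of width $\pi w$ survives for a time
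at least
\begin{equation}\label{eq:pancake}
 w\varrho-C\log\varrho,
\end{equation}
where $C$ depends on $n$ and an upper bound for $w$.

We also need some explicit control of the constant in the convexity estimate.
The proof is the classical one \cite{Huisken84,HS99,Langford17}, with the
dependence on $\varepsilon$ recorded.

\begin{lemma}\label{lem:rate}
There is a constant $C$, depending on $X$, such that
$\kappa_1\ge-\varepsilon H-\exp(C\varepsilon^{-8})$ for every
$\varepsilon\in(0,1)$.
\end{lemma}

\begin{proof}
Put $a=A/H$, $q=|\nabla A|/H$, $\varepsilon'=\varepsilon/(L^2+\log n)$ and
\[
 G=\bigl(\varepsilon'\log\tr e^{-a/\varepsilon'}
 +\varepsilon'|a|^2-2\varepsilon\bigr)_+ .
\]
Then $G\le C$, and $G\ge\varepsilon$ wherever $\kappa_1\le-3\varepsilon H$. On
$\{G>0\}$ we have $\kappa_1\le-\varepsilon H$ and $\kappa_n\ge H/n$. In a
principal frame, the Codazzi equations give
$a_{jj}\nabla_i\log H=\nabla_ja_{ij}-\nabla_ia_{jj}$ for $i\ne j$. Taking
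$j\in\{1,n\}$, we find $q\le C|\nabla a|/\varepsilon$ on $\{G>0\}$. There $G$
is a function of $a$ with Hessian at least $2\varepsilon'$, and
$(\nabla_t-\Delta)a=2\nabla_{\nabla\log H}a$. Hence
\[
 \heat G\le2\langle\nabla\log H,\nabla G\rangle-c\varepsilon^3q^2 .
\]
For $p\ge4$ and $1\le\sigma\le3n$, the function $v=G^pH^\sigma$ therefore
satisfies
\begin{equation}\label{eq:v}
 \heat v\le\Bigl(\sigma|A|^2-\frac{p^2}2|\nabla\log G|^2
 +(C-cp\varepsilon^3)q^2\Bigr)v .
\end{equation}
By Simons' identity, $S=A\otimes A^2-A^2\otimes A$ is a linear combination of
components of $\nabla^2A$. Moreover $|S|^2\ge c\varepsilon^2H^6$ on $\{G>0\}$.
Integration by parts gives
\[
 c\varepsilon^2\int vH^2\,d\mu_t\le\int vH^{-4}|S|^2\,d\mu_t
 \le C\int v\bigl(q^2+pq|\nabla\log G|\bigr)d\mu_t .
\]
By Young's inequality and \eqref{eq:v}, $\int v\,d\mu_t$ is nonincreasing
whenever $p\ge C\varepsilon^{-7}$.

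Fix $p=C\varepsilon^{-7}$. By \eqref{eq:v}, $\heat(G^pH)\le L^2G^pH^3$. The
exponents $(np,3n)$ show that the right-hand side has $L^n$-norm at most $C^p$
at each time. The backward heat kernel centered at time $t_0$ has bounded
integral, so its $L^{n/(n-1)}$-norm is at most $C(t_0-t)^{-1/2}$. The weighted
form of the monotonicity formula \cite{Huisken90} now yields $G^pH\le C^p$.
Thus $H\le(C/\varepsilon)^p$ wherever $\kappa_1\le-3\varepsilon H$, and the
lemma follows from $|A|\le LH$.
\end{proof}

Since $H>0$, the map $X$ is a local diffeomorphism from
\[
 \cN=M\times(0,T)
\]
to $\R^{n+1}$. We give $\cN$ the flat pullback metric and denote its time
function by $\tau$. The slices $\{\tau=t\}$ are embedded in $\cN$, and
\begin{equation}\label{eq:tau}
 D\tau=-\frac{\nu}{H},\qquad D^2\tau|_{\nu^\perp}=-\frac AH,\qquad
 \operatorname{div}\nu=H .
\end{equation}
A \emph{lift} of a set $E\subset\R^{n+1}$ is a continuous right inverse of $X$
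on $E$. Once a lift is chosen, we regard $\tau$ as a function on $E$. Two
lifts of a connected set that agree at one point agree everywhere. A lift of a
compact set can be continued along a deformation of that set for as long as
$\tau$ stays in a compact subinterval of $(0,T)$, because $M$ is closed.

A \emph{rescaled flow} is obtained from $X$ by a rigid motion, a parabolic
dilation, and a translation that moves some time in $[T/2,T)$ to $0$. In the
original scale, the sets lifted in Sections~\ref{sec:curvature}--\ref{sec:main}
lie within a small distance of $\{\tau\ge T/2\}$. Since $|D\tau|\le1/h_0$, they
lie in $\{\tau\ge T/4\}$. The next two lemmas, which are scale invariant,
therefore apply to them.

The first is the exterior half of Andrews' theorem \cite{Andrews12}, carried
out in $\cN$. The interior half was extended in a similar spirit to Alexandrov
immersed flows by Lambert--M\"ader-Baumdicker \cite{LMB24}.

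\begin{lemma}\label{lem:ball}
There is $\alpha>0$ with the following property. For $P\in\cN$ with
$\tau(P)\ge T/4$, the closed ball $\BB(P)\subset\R^{n+1}$ of radius
$\alpha/H(P)$ and center $X(P)+\alpha\nu(P)/H(P)$ has a lift through $P$ on
which $\tau\le\tau(P)$.
\end{lemma}

\begin{proof}
For $a>0$ put $\varphi=e^tH/a$, and let $\BB_a(P)$ be the corresponding
tangent ball of radius $1/\varphi(P)$. Choose $a<\min\{1/L,h_0^2T/16\}$ so
small that, when $\tau(P)=T/4$, the ball $\BB_a(P)$ lifts with $\tau<\tau(P)$
away from $P$. Note that $\varphi+\kappa_1>0$, and that $\tau\ge T/8$ on every
lift under consideration.

Suppose this property does not persist. By compactness there are a first time
$t_1$ and distinct points $P=(p,t_1)$, $Q=(q,t_1)$ such that $\BB_a(P)$ lifts
into $\{\tau\le t_1\}$ and the lift contains $Q$. For $(p',q',t)$ near
$(p,q,t_1)$ with $t\le t_1$, the point $X(q',t)$ is not interior to
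$\BB_a(p',t)$, since its lift would be $(q',t)$. Thus
\[
 \varphi(p',t)\ge
 \frac{2\langle X(q',t)-X(p',t),\nu(p',t)\rangle}{|X(q',t)-X(p',t)|^2},
\]
with equality at $(p,q,t_1)$. In this situation the two-point computation of
\cite{Andrews12,ALM13}, which involves only neighborhoods of $p$ and $q$, gives
$\heat\varphi\le|A|^2\varphi$ at $P$. This contradicts
$\heat\varphi=|A|^2\varphi+\varphi$. Hence $\alpha=ae^{-T}$ works.
\end{proof}

\begin{lemma}\label{lem:valley}
If a segment of length $\ell$ lifts into $\{\tau\ge T/4\}$, and $\tau\ge t$ at
both endpoints, then $\tau\ge t-\ell^2/\alpha$ on the whole segment.
\end{lemma}

\begin{proof}
Let $e$ be the direction of the segment, and let $P$ be a point of it with
$\tau(P)<t$. The line meets $\BB(P)$ in a chord that starts at $X(P)$ and has
length $2\alpha|\partial_e\tau(P)|$. By Lemma~\ref{lem:ball}, the chord
contains neither endpoint. Hence $|\partial_e\tau|\le\ell/(2\alpha)$ wherever
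$\tau<t$, and we integrate.
\end{proof}

\section{Proof of Theorem~\ref{thm:curvature}}\label{sec:curvature}

A \emph{ceiling} is a lift of a horizontal disc $B\times\{b\}$. If $\tau<t$ on
the ceiling, its \emph{height function} at time $t$ is
\[
 u(x,t)=\inf\bigl\{y:\{x\}\times[y,b]\text{ lifts from the ceiling into }
 \{\tau<t\}\bigr\}\in[-\infty,b).
\]
It is upper semicontinuous in $x$ and nonincreasing in $t$. When it is finite,
the segment lifts down to $(x,u(x,t))$, and $\tau=t$ at that point.

The last step of the next proof follows Haslhofer--Kleiner \cite{HK17} and
uses White's one-sided minimization \cite{White00}. The first two steps
replace the interior balls used in \cite{HK17}.

\begin{proposition}\label{prop:sheet}
For every $\Lambda\ge1$ there is $\delta>0$ with the following property.
Suppose a rescaled flow has a ceiling $B_{1/\delta}\times\{0\}$ on which
$\tau\le-1/\delta$, and that $u(0,0)\ge-\delta$. Then $u$ is a smooth
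graphical solution on $B_\Lambda\times[-\Lambda,-1/\Lambda]$, and
$|u|+|Du|+|D^2u|\le1/\Lambda$ there.
\end{proposition}

\begin{proof}
By \eqref{eq:tau}, the unit of length is at most $\delta^2/h_0$ in the
original scale. Consider any sequence of such flows with $\delta\to0$. It
suffices to show that $u\to0$ locally smoothly on $\R^n\times(-\infty,0)$. Fix
$\eta>0$.

\step{The sheet has no holes.}
We claim that $u(\cdot,-\eta)\to0$ locally uniformly. Fix a small $m>0$. We
first show that, eventually, any given ball $B_m(x_0)$ contains a point with
$u(x,-\eta/2)\ge-m$.

Suppose not. Take a ball $B'$ that contains $0$ and $B_m(x_0)$ in its
interior. Let $v$ be a graphical solution on $B'\times[-\eta/2,0]$ with zero
boundary values, whose initial data are nonzero, supported in $B_m(x_0)$, and
valued in $[-m,0]$. At $t=-\eta/2$ the region $\{v(x,t)\le y\le0\}$ lifts into
$\{\tau<t\}$. This persists up to $t=0$. Indeed, $\tau$ has no critical points,
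so a first failure would be an interior first contact of the graph of $v$ with
$\{\tau=t\}$. Hence $-\delta\le u(0,0)\le v(0,0)<0$, which is false for small
$\delta$.

Next, for $x$ on a segment $[x_1,x_2]$ and $t\le0$,
\begin{equation}\label{eq:quasiconcave}
 u(x_1,t),\,u(x_2,t)\ge-m\quad\Longrightarrow\quad
 u\bigl(x,\,t-\alpha^{-1}(|x_1-x_2|^2+m^2)\bigr)\ge-m .
\end{equation}
To see this, we may assume that $u(x,t)<-m$, and shrink the segment until
$u(\cdot,t)<-m$ on its interior. The rectangle $[x_1,x_2]\times[-m,0]$ then
lifts, and each vertical side contains a point with $\tau=t$. Apply
Lemma~\ref{lem:valley} to the segment joining these two points.

Eventually each point of a given compact set lies in a simplex of diameter at
most $Cm$ whose vertices satisfy $u(\cdot,-\eta/2)\ge-m$. Using
\eqref{eq:quasiconcave} $n$ times, we get $u(\cdot,-\eta/2-Cm^2)\ge-m$ on that
set. This proves the claim.

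\step{The sheet is embedded.}
Fix $R>0$. The set $V=\{x\in B_R,\ u(x,-2\eta)<y\le0\}$ is lifted from the
ceiling. We claim that, eventually, $E_t=V\cap\{\tau\le t\}$ is closed for all
$t\le-3\eta$. If $(x,y)$ is a limit point of $E_t$, then the segment above it
lifts into $\{\tau\le-2\eta\}$, and $\tau(x,y)\le t$. If $(x,y)\notin V$, then
$\tau=-2\eta$ at some point above it, while $\tau=-\eta$ at the point
$(x,u(x,-\eta))$ below it. These two points are $o(1)$ apart, in contradiction
with Lemma~\ref{lem:valley}.

Thus $N_t=V\cap\{\tau=t\}$, for $-R\le t\le-3\eta$, is a smooth, properly
embedded flow over the interior of $B_R$. It lies in $\{|y|\le o(1)\}$ and
contains the graph of $u(\cdot,t)$.

\step{The sheet is smooth.}
For a ball $B\subset B_R$, integrate $\operatorname{div}\nu>0$ over
$E_t\cap(B\times\R)$. The outer normal along $N_t$ is $-\nu$, so
\[
 |N_t\cap(B\times\R)|\le|B|+o(1).
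\]
By the localized monotonicity formula, the Gaussian density ratios of $N_t$ at
small scales are eventually as close to $1$ as we please. White's local
regularity theorem \cite{White05} then bounds the curvature on interior
subsets. Hence $N_t$ converges smoothly to $\{y=0\}$, with multiplicity one by
the area bound. Since $R$ and $\eta$ were arbitrary, the proposition follows.
\end{proof}

\begin{lemma}\label{lem:ceiling}
For every $\delta\in(0,1)$ there is $\epsilon>0$ with the following property.
Suppose a point $P$ of a rescaled flow satisfies $X(P)=0$, $\tau(P)=0$,
$\nu(P)=e_{n+1}$ and $H(P)\le\epsilon$. Then the box
$B_{1/\delta}\times[\delta,1]$ lies in $\BB(P)$, and $\tau\le-1/\delta$ on it.
\end{lemma}

\begin{proof}
We may take $\epsilon=H(P)$. Define
\[
 \Psi=\frac H\epsilon+|X|^2+\frac{|\nu-e_{n+1}|^2}{\epsilon}
 +\frac{y^2}{\sqrt\epsilon}+(2n+1)t ,
\]
so that $\Psi(P)=1$. Let $Z$ be the component of
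$\{\Psi\le2,\ -1/\delta\le t\le0\}$ that contains $P$. On $Z$, each of the
first four terms of $\Psi$ is at most $C/\delta$. For small $\epsilon$ it
follows that
\[
 \heat\Psi\ge1-\frac{2L^2H^2}{\epsilon}
 -\frac{2|\nu-e_{n+1}|^2}{\sqrt\epsilon}>0\qquad\text{on }Z .
\]
Hence the minimum of $\Psi$ on $Z$ is attained at time $-1/\delta$. The same
bounds show that, for small $\epsilon$, every ball $\BB(Q)$ with $Q\in Z$
contains the box. The resulting lift of the box depends continuously on $Q$,
so it is independent of $Q$. Now choose $Q$ with $\tau(Q)=-1/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
Rescale so that $\rho=1$ and $P=(p,t_0)$ is as in Lemma~\ref{lem:ceiling}.
That lemma provides a ceiling at height $\delta$, and its height function
satisfies $u(0,0)=0$. Apply Proposition~\ref{prop:sheet} with $2\Lambda$ in
place of $\Lambda$, and with $\delta\le1/(2\Lambda)$.
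\end{proof}

\section{The edge of a thin double sheet}\label{sec:edge}

A Grim hyperplane of width $\pi w$ moves with speed $1/w$. We show that the
edge of any thin double sheet obeys the same law, up to a controlled error.
For convex flows in a slab, this law underlies the squash-down of
\cite{BLT22}. Lemma~\ref{lem:expand} is also related to White's expanding hole
theorem \cite{White00}.

Consider a rescaled flow and a ball $B\subset\R^n$. Suppose we have a ceiling
over $B$ at height at least $b\ge1$, with height function $u^+$. Suppose we
also have a \emph{floor} over $B$ at height at most $-b$, whose height function
$u^-$ is defined symmetrically by lifting upward. Assume that, for some
$t_*<0$,
\begin{equation}\label{eq:trapped}
 u^+(\cdot,t_*)<b,\qquad u^-(\cdot,t_*)>-b\qquad\text{on }B .
\end{equation}
The two sheets are allowed to cross. If the vertical segment over $x$ has a
lift that joins the ceiling to the floor inside $\{\tau<0\}$, we put
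\[
 \phi(x)=-\max_y\tau(x,y).
\]
Otherwise we put $\phi(x)=0$. The function $\phi$ is continuous, and where it
is positive, $-\phi(x)$ is the time at which the edge passes over $x$. Note
that
\begin{equation}\label{eq:ordered}
 -b<u^-(x,t)\le u^+(x,t)<b
 \qquad\text{if }\phi(x)>0\text{ and }t_*\le t\le-\phi(x).
\end{equation}
In the next three lemmas, $C_0$ and $C$ depend only on $b$ and $X$. Statements
about $u^+$ have symmetric counterparts for $u^-$.

\begin{lemma}\label{lem:smooth}
If $B_{C_0}(x)\subset B$, $t\le0$ and $u^+(x,t)\ge-b$, then $u^+$ is a smooth
graphical solution with $|Du^+|\le1$ on $B_1(x)\times[t_*+C_0,t-C_0]$.
\end{lemma}

\begin{proof}
The disc at height $b$ is a ceiling on which $\tau<t_*$. Apply
Proposition~\ref{prop:sheet} with $\Lambda=2$, at the scale $\sigma=2b/\delta$,
at each time in $[t_*+\sigma^2/\delta,t]$.
\end{proof}

In the following two lemmas we assume that $\varrho\ge C_0$,
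$B_{2\varrho}(x_0)\subset B$, $-b\le a_-<a_+\le b$ and $a_+-a_-=\pi w$.

\begin{lemma}\label{lem:expand}
Suppose that $t_*\le t_0<0$, and that $u^+(\cdot,t_0)\le a_+$ and
$u^-(\cdot,t_0)\ge a_-$ on $B_{2\varrho}(x_0)$. Then
\[
 \phi(x)\ge\min\{\phi(x_0),|t_0|\}-w|x-x_0|-C\sqrt\varrho
 \qquad\text{for }x\in B_\varrho(x_0).
\]
\end{lemma}

\begin{proof}
Translate so that $x_0=0$ and $a_\pm=\pm a$. Put $v=w+\varrho^{-1/2}$ and
\[
 \psi(y)=v^2\log\frac{\cos(y/v)}{\cos(a/v)},\qquad\text{so that}\qquad
 0\le\psi\le Cv\log\varrho\quad\text{on }[-a,a].
\]
Suppose the cylinder $Z=B_{\varrho_1}\times[-a,a]$ lifts into $\{\tau<t_1\}$,
compatibly with the ceiling and the floor, where $t_1>t_0$. For $k\ge1$ define
\[
 F(x,y)=t_1+k\bigl(v(|x|-\varrho_1)+\psi(y)\bigr),\qquad
 E_t=Z\cup\{|x|\ge\varrho_1,\ |y|\le a,\ F\le t\}.
\]
We claim that $E_t$ lifts into $\{\tau<t\}$ for $t_1\le t\le0$, as long as it
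lies over $B_{2\varrho}$, provided that
\begin{equation}\label{eq:k}
 k>L\qquad\text{or}\qquad k\bigl(1-(n-1)v/\varrho_1\bigr)>1 .
\end{equation}

At a first time $t$ of failure, $\tau=t$ at some point of $\partial E_t$. This
point is not in $Z$. Nor is it on the faces $|y|=a$, where $\tau\le t_0$. It
therefore lies on $\{F=t\}$, and $\tau\le F$ on the nearby part of
$\{F\le t\}$. Hence $D\tau=\mu DF$ with $\mu\ge1$, and $A/H\ge-\mu D^2F$ on the
tangent space. The eigenvalues of $-D^2F$ on that space are $k$, once, and
$-kv/|x|$, with multiplicity $n-1$. Since $|A/H|\le L$ and $\tr(A/H)=1$, this
contradicts \eqref{eq:k} and proves the claim.

Let $s=\min\{\phi(0),|t_0|\}$. We may assume $s\ge C\sqrt\varrho$. Apply the
claim first with $\varrho_1=0$, $t_1=1-s$ and $k=L+1$. This lifts the cylinder
over $B_{\sqrt\varrho}$ into $\{\tau<-s+C\sqrt\varrho\}$. A second application,
with $\varrho_1=\sqrt\varrho$ and $k=1+C/\sqrt\varrho$, gives the lemma.
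\end{proof}

Taking $a_\pm=\pm b$ and $t_0=t_*$, we obtain in particular
\begin{equation}\label{eq:crude}
 \min\{\phi(x'),|t_*|\}\le\phi(x)+C(1+|x-x'|)
 \qquad\text{if }B_{2|x-x'|+2C_0}(x')\subset B .
\end{equation}

\begin{lemma}\label{lem:retreat}
Suppose that $\phi>0$ on $B_{2\varrho}(x_0)$, that $t_*+\varrho^2\le t_0<0$,
and that $u^+(\cdot,t_0)\ge a_+$ and $u^-(\cdot,t_0)\le a_-$ on
$B_\varrho(x_0)$. Then
\[
 \max_{B_\varrho(x_0)}\phi\ge\phi(x_0)+w\varrho-C\sqrt\varrho
 -C|t_0|/\varrho .
\]
\end{lemma}

\begin{proof}
Let $s$ be the maximum, and put $t_1=\max\{t_0,-s-\sqrt\varrho\}$. Take
$x\in B_\varrho(x_0)$ and $t=-s-d\in(t_0,t_1)$. By \eqref{eq:crude}, we have
$0<\phi\le s+d/2$ on the ball of radius $c\min\{d,\varrho\}$ about $x$. Hence
\eqref{eq:ordered}, Lemma~\ref{lem:smooth} and \eqref{eq:interior} give
$|u^\pm_t(x,t)|\le C\min\{d,\varrho\}^{-2}$. Between $t_0$ and $t_1$, each sheet
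therefore moves by at most
\[
 m=C\varrho^{-1/2}+C|t_0|\varrho^{-2}.
\]
We may assume $m<w$. By Lemma~\ref{lem:valley}, $\tau>t_1-C$ on
$B_\varrho(x_0)\times[a_-+m,a_+-m]$. Start a pancake in this box at time
$t_1-C$. By the maximum principle it stays in $\{\tau>t\}$ until it shrinks to
a point over $x_0$. Thus \eqref{eq:pancake} gives
$-\phi(x_0)\ge t_1+(w-m)\varrho-C\log\varrho$.
\end{proof}

In a suitable limit, Lemmas~\ref{lem:expand} and~\ref{lem:retreat} become the
eikonal equation $|D\Phi|=w$, where $\pi w$ is the gap between the sheets. The
following rigidity theorem concerns that limit.

\begin{proposition}\label{prop:eikonal}
Let $W$ solve the heat equation on $\R^n\times(-\infty,0)$, with
\[
 W_t\le0,\qquad D^2W\le\gamma|W_t|\,\mathrm{Id},\qquad (n-9)\gamma<8 .
\]
Put $w=\lim_{t\uparrow0}W(\cdot,t)\in[-\infty,\infty)$. Let $\Phi\ge0$ be a
function on $\R^n$ with $O=\{\Phi>0\}\ne\varnothing$. Assume that
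\begin{enumerate}
\item[(a)] $w\ge0$ on $O$;
\item[(b)] for every $x$ and every $a>w_+(x)$, $\Phi$ is $a$-Lipschitz near $x$;
\item[(c)] $\max_{B_s(x)}\Phi\ge\Phi(x)+w(x)s-o(s)$ as $s\to0$, locally
uniformly in $O$.
\end{enumerate}
Then either $W$ is constant or $O$ is a half-space.
\end{proposition}

\begin{proof}
Assume that $W$ is not constant. Over $O$ it is locally bounded up to $t=0$, so
it extends smoothly, and $w$ is superharmonic there. If $w$ vanished at a point
of $O$, it would vanish nearby. The strong maximum principle would then give
$W_t\equiv0$, hence $D^2W\equiv0$ and $W\equiv0$. Therefore $w>0$ on $O$.

By (b), the change of $\Phi$ along any path is at most $\int w_+\,ds$. Iterate
(c) and let the step size tend to zero. For each $x\in O$ this produces a
unit-speed curve $z:[0,\infty)\to O$ with $z(0)=x$ and
\[
 f(s):=\Phi(z(s))=\Phi(x)+\int_0^sw(z).
\]
The curve minimizes length for the metric $w^2|dx|^2$, so it is smooth and
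satisfies $(wz')'=Dw$. Primes denote derivatives along $z$.

By the Widder representation of nonnegative ancient solutions \cite{LZ19},
$-W_t=\int e^{\xi\cdot x+|\xi|^2t}\,d\mu(\xi)$ for some measure $\mu\ge0$ on
$\R^n$. Put $c_*=\mu(\{0\})$. Then $-W_t$ is convex in $x$ and decreases to
$c_*$ as $t\to-\infty$. In particular $D^2W$ is nonincreasing in $t$, and so
\begin{equation}\label{eq:widder}
 \Delta W\le-c_*,\qquad D^2W\le\gamma c_*\,\mathrm{Id}.
\end{equation}

\step{The constant $c_*$ vanishes.}
Let $e$ be a unit normal field along $z$ that is parallel in the normal bundle,
and let $\chi\in C_c^\infty(0,\infty)$. The second variation of length in the
direction $\chi e$ gives
\[
 \int w\chi'^2+\chi^2\Bigl(D^2w(e,e)-\frac{2(Dw\cdot e)^2}{w}\Bigr)\,ds\ge0 .
\]
Sum over an orthonormal frame, and use $w''=D^2w(z',z')+|(Dw)^\perp|^2/w$. This
yields
\[
 c_*\int\chi^2\,ds\le\int w\bigl((n-1)\chi'^2-(\chi^2)''\bigr)\,ds .
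\]
Take $\chi=s^{-1/2}\psi(N^{-1}\log s)$ with $0\ne\psi\in C_c^\infty(1,2)$. The
factor multiplying $w$ is then $s^{-3}\bigl(\frac{n-9}4\psi^2+O(1/N)\bigr)$. By
\eqref{eq:widder}, $0<w\le\frac12\gamma c_*s^2+C(1+s)$. Dividing by $N$ and
letting $N\to\infty$, we get $c_*\le\frac18(n-9)_+\gamma c_*$. Hence $c_*=0$.

It follows that $W(\cdot,t)$ and $w$ are concave. Since $W$ is not constant,
$w$ is negative on some half-space, and $\Phi$ vanishes there.

\step{The function $\Phi$ is convex.}
Let $x\in O$ with $Dw(x)\ne0$. By concavity, the segment of length $w/|Dw|$ from
$x$ in the direction $-Dw$ ends outside $O$. Estimating $\int w_+\,ds$ along it,
we obtain
\[
 2\Phi|Dw|\le w^2\qquad\text{on }O .
\]
Along $z$ this gives $2f|f''|\le f'^2$, so $p=w/\sqrt f$ is nonincreasing.
Consequently
\[
 f\le C(1+s)^2,\qquad w\le C(1+s),\qquad
 \frac{|Dw|}w\le\frac{f'}{2f}\le C .
\]
Put $I(S)=\int_0^Sw^{-1}\,ds$ and $J(S)=\int_0^S(w')_-\,w^{-1}\,ds$. Then
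$I\to\infty$, and we claim that $J=o(I)$. If $\inf p>0$, then
$J\le\log(p(0)/\inf p)$. Otherwise $w=o(s)$, and
$J\le\frac12\log(f(S)/f(0))=O(\log S)=o(I)$.

Let $\chi(s)=1-I(s)/I(S)$. Let $v\in\R^n$ be so small that $|Dw||v|\le w$ along
$z$, and put $a=z'\cdot v$. The paths $z\pm\chi v$ join $x\pm v$ to $z(S)$, and
\[
 w_+(z\pm\chi v)\le w\pm\chi(wa)',\qquad
 |z'\pm\chi'v|\le1\pm\chi'a+\tfrac12\chi'^2|v|^2 .
\]
The sum of their weighted lengths therefore exceeds $2\int_0^Sw\,ds$ by at most
\[
 \frac{|v|^2}{I(S)}-\frac1{I(S)}\int_0^S\chi
 \Bigl((a^2)'+\frac{2a^2w'}w\Bigr)ds\le\frac{2|v|^2(1+J(S))}{I(S)} .
\]
Letting $S\to\infty$, we find $\Phi(x+v)+\Phi(x-v)\ge2\Phi(x)$ for small $v$.
This inequality is trivial when $x\notin O$, so $\Phi$ is convex. A nonnegative
convex function that vanishes on a half-space is a monotone function of one
linear coordinate. Hence $O$ is a half-space.
\end{proof}

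\begin{remark}\label{rem:nine}
Let $w=x_1^2-\lambda(x_2^2+\dots+x_n^2)$ and $W=w+t\Delta w$. Then $W_t<0$ when
$\lambda>1/(n-1)$. By Hardy's inequality, the positive $x_1$-axis is a stable
geodesic of $w^2|dx|^2$ when $\lambda\le1/8$. The two conditions are compatible
exactly when $n\ge10$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Here is the plan. A collapsed model that does not come from a curve has edges
arriving from two independent directions. We follow these edges backward in the
original flow, up to the largest scale $r$ at which the two sheets remain in a
slab of nearly the same width. At that scale Proposition~\ref{prop:eikonal}
allows only one direction.

The difficulty is that the number of dyadic scales between the model and $r$
is unbounded, so the two directions could merge slowly. We show that the
presence of two directions forces the oscillation of the sheets to decay from
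one scale to the next. The errors are then summable, which in turn keeps the
directions apart.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{Reduction to a slab.}
By Lemma~\ref{lem:rate}, a singularity model has $A\ge0$. By the strong maximum
principle, the times at which $A$ has rank at least two form an interval
$(t_1,0]$, and before that interval the flow splits off $\R^{n-1}$. If the
interval is empty, then (ii) holds.

Otherwise, Sacksteder's theorem \cite{Sacksteder60} shows that for $t>t_1$ the
slice is the embedded boundary of a convex set $\Omega_t$. If $t_1$ were finite,
the convex set $\bigcup_{t>t_1}\Omega_t$ would contain a tubular neighborhood of
an $(n-1)$-plane. By comparison with spheres, $\Omega_t$ would contain that
plane for $t$ near $t_1$, which is impossible. So the model is a convex ancient
flow that does not split off $\R^{n-1}$.

Suppose, for a contradiction, that it is collapsed. By
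Proposition~\ref{prop:convex}, we may normalize so that it sweeps out
$\Sigma=\{|y|<\pi/2\}$, and its arrival time $\tau_\infty$ is concave. Since
$\partial\Omega_0$ is not flat, $\Omega_0$ does not project onto $\R^n$. We
translate so that the $y$-axis has positive distance from $\Omega_0$.

From now on we work with the approximating rescaled flows, and usually omit the
index $k$. Every compact subset of $\R^{n+1}\setminus\overline\Omega_0$ lifts for
large $k$, and locally uniformly
\begin{equation}\label{eq:conv}
 \tau\to\tau_\infty\ \text{ on }\Sigma\setminus\overline\Omega_0,\qquad
 \tau\to-\infty\ \text{ on }\R^{n+1}\setminus\Sigma .
\end{equation}
Inside $\Sigma$ this follows from smooth convergence. For the rest, note that
$\partial\Omega_t\to\partial\Sigma$ locally smoothly as $t\to-\infty$. Hence,
over a given compact set and for very negative $t$, long vertical segments
leaving $\{\tau=t\}$ outward lie in the balls of Lemma~\ref{lem:ball}. We denote
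the lift of the origin by $o$.

\step{Two directions.}
The function $\phi_\infty(x)=-\sup_y\tau_\infty(x,y)$ is convex and nonnegative.
By \eqref{eq:conv}, it is the limit of the functions $\phi$ formed with a ceiling
and a floor outside $\Sigma$. Put $g(x)=\lim_{s\to\infty}\phi_\infty(sx)/s$.
Lemma~\ref{lem:expand}, with $a_\pm=\pm\pi/2$, shows that $g$ is $1$-Lipschitz.

For $|y|\le a<\pi/2$, write $(x,y)=(1-\vartheta)(0,y')+\vartheta(x/\vartheta,y'')$,
where $\vartheta=\vartheta(a)$ is small and $y''$ nearly maximizes
$\tau_\infty(x/\vartheta,\cdot)$. Concavity gives
\begin{equation}\label{eq:gbound}
 -\tau_\infty(x,y)\le g(x)+C(a).
\end{equation}
We insert pancakes of width $2a$ over the balls $B_{Rs}(Rx)$, and let
$R\to\infty$ and $a\to\pi/2$. By \eqref{eq:pancake} and \eqref{eq:gbound},
$\max_{B_s(x)}g\ge g(x)+s$ wherever $g(x)>0$. Thus $|Dg|=1$ almost everywhere on
$\{g>0\}$. (For flows of bounded curvature, this is the circumscription theorem
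of \cite{BLT22}.)

Each such gradient $\xi$ satisfies $g(\xi)=1$. If all of them were parallel, then
$g$ would vanish on a hyperplane, and by \eqref{eq:gbound} the model would split
off $\R^{n-1}$. After a rotation, there is therefore $\beta\in(0,\pi/2)$ with
\begin{equation}\label{eq:directions}
 g(\xi_1)=g(\xi_2)=1,\qquad \xi_{1,2}=\cos\beta\,e_1\pm\sin\beta\,e_2 .
\end{equation}

With $\ell=6/\sin\beta$, define
\[
 \chi(z)=-z_1-\ell^{-2}z_2^2+z_3^2+\dots+z_n^2,\qquad
 \cD=\{z_1\le2,\ |z_2|\le\ell,\ \chi\le3\}.
\]
The set $\cD$ is compact and contains $B_1$, on which $\chi\le2$. At each point of
$\cD$ we have $|D\chi|\ge1$, and there is a unit vector $e\perp D\chi$ in the
$(z_1,z_2)$-plane with $D^2\chi(e,e)\le-c$. On the flat faces $z_1=2$ and
$|z_2|=\ell$ we have $\max_i\xi_i\cdot z\ge2\cos\beta$. Fix $c_0>0$ with
$c_0\cD\subset B_{1/2}$, and put $\theta=\min\{\frac12c_0\cos\beta,\frac1{32}\}$.

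We shall choose constants $K$, $\omega_*$, $\zeta$ and $\rho_0$, in this order,
with $\zeta\le\omega_*$ and $\rho_0^{-1/2}\le\omega_*$. The index $k$ is then taken
large. The constants $C$ and $c$ do not depend on $\omega_*$, $\zeta$, $\rho_0$
or $k$.

\step{The scale $r$.}
Put $b_0=\pi/2+\zeta<2$. Consider unit vectors $e$ in a fixed small neighborhood
of $e_{n+1}$, so that the segments $[-2,2]e$ stay away from $\Omega_0$. Call
$(e,r)$ \emph{admissible} if the segment $[-b_0,b_0]e$, together with the two
discs of radius $r$ perpendicular to it at its endpoints, lifts through $o$ with
$\tau\le-r^2$ on the discs. Since $|D\tau|\le(\lambda_kh_0)^{-1}$, admissibility
implies
\begin{equation}\label{eq:lambda}
 \lambda_kr^2\le C .
\end{equation}
Choose an admissible pair $(e,r)$ such that no pair $(e',2r)$ is admissible. By
\eqref{eq:conv}, $r\to\infty$. Also $e\to e_{n+1}$, since a tilted disc would
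enter $\Sigma$. We rotate so that $e=e_{n+1}$.

Apply Proposition~\ref{prop:sheet} to the upper disc at the scale $r^{3/4}$. During
the time interval $[-2r^{3/2},-r^{3/2}]$, the resulting sheet descends by at most
$b_0$ along the axis. So there is a point $Q$ on the axis with $rH(Q)\to0$,
$\tau(Q)/r^2\to0$ and $\nu(Q)\to e_{n+1}$. Lemma~\ref{lem:ceiling}, applied at $Q$
at the scale $r$, gives a ceiling $B_{r/\delta_k}\times\{\delta_kr\}$ on which
$\tau\le-r^2/\delta_k$, where $\delta_k\to0$ and $\delta_kr\to\infty$. We construct
a floor in the same way, and define $u^\pm$ and $\phi$ from this pair. By
Proposition~\ref{prop:sheet}, for every $\Lambda$ the functions $u^\pm$ are
eventually smooth on $B_{\Lambda r}\times[-\Lambda r^2,-r^2/\Lambda]$, with
gradient $o(1)$.

Since $\tau(0,b_0)\le-r^2$, Lemma~\ref{lem:valley} on the axis gives
$u^+(0,-r^2/2)<b_0$. As $x$ moves radially in $B_r$, the value $u^+(x,-r^2/2)$
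cannot reach $b_0$, because $\tau\le-r^2$ on the admissible disc. Hence
\begin{equation}\label{eq:tight}
 u^+(\cdot,-r^2/2)<b_0,\qquad u^-(\cdot,-r^2/2)>-b_0\qquad\text{on }B_r .
\end{equation}
Section~\ref{sec:edge} therefore applies with $B=B_r$, $b=2$ and $t_*=-r^2/2$.
Since $\phi(0)$ is bounded, Lemma~\ref{lem:expand} gives
\begin{equation}\label{eq:lip}
 |\phi(x)-\phi(x')|\le(1+\zeta)|x-x'|+C\sqrt{1+|x-x'|}
 \qquad\text{on }B_{r/8}.
\end{equation}

\step{Oscillation of the sheets.}
All scales $\rho$ considered below lie in $[\rho_0,r/\rho_0]$. Put
\[
 G_\rho=B_\rho\cap\{\phi\ge\theta\rho\},\qquad
 w(\rho)=\pi^{-1}(u^+-u^-)(0,-\rho^2).
\]
The function $w(\rho)$ is nondecreasing, and $|w(\rho)-1|\le\zeta$ when $\rho_0$ is
large. Let $\omega(\rho)$ be the supremum of $|u^\pm-u^\pm(0,-\rho^2)|$, over both
signs and over the set
\[
 \bigl(B_\rho\times\{-\rho^2\}\bigr)\cup
 \bigl(G_\rho\times[-\rho^2,-\rho^{3/2}]\bigr).
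\]
In estimating $\omega$ we treat only $u^+$. For $0<\sigma\le1$ we have
\begin{equation}\label{eq:late}
 \inf_{G_\rho\times[-\rho^2,-\rho^{3/2}]}u^+
 \ge\inf_{B_{2\rho}}u^+(\cdot,-\sigma\rho^2)-Ce^{-c/\sigma}.
\end{equation}
For $t\le-\sigma\rho^2$ this follows from monotonicity in time. For later times,
let $\bar x\in G_\rho$ and $d=\theta\rho/(4\sqrt n)$. By \eqref{eq:lip},
$0<\phi\le C\rho$ on the cube $\max_i|x_i-\bar x_i|\le d$. By \eqref{eq:ordered} and
Lemma~\ref{lem:smooth}, $u^+$ is smooth and greater than $-2$ on this cube up to
time $-\rho^{3/2}$. The function
\[
 u^++4\sum_{i,\pm}\exp\bigl(\pm a(x_i-\bar x_i)-ad+a^2(t+\sigma\rho^2)\bigr),
 \qquad a=\frac{d}{2\sigma\rho^2},
\]
is a supersolution for $\partial_t-a^{ij}\partial_{ij}$, and it exceeds $2$ on the
sides of the cube. The minimum principle gives \eqref{eq:late}.

Given $\omega_*$, we may now arrange that
\begin{equation}\label{eq:soft}
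 \omega(\rho)\le\omega_*\qquad\text{for all }\rho\in[\rho_0,r/\rho_0].
\end{equation}
Indeed, choose $\sigma$ with $Ce^{-c/\sigma}\le\omega_*/2$. For large $\rho_0$,
Proposition~\ref{prop:sheet} and \eqref{eq:tight} show that $b_0-u^+$ is a positive
solution of a uniformly parabolic equation on
$B_{4\rho}\times[-2\rho^2,-\sigma\rho^2/2]$. It is at most $2\zeta$ at
$(0,-\sigma\rho^2/2)$. By the Harnack inequality, it is at most $C(\sigma)\zeta$ on
$B_{2\rho}\times[-\rho^2,-\sigma\rho^2]$. For small $\zeta$, \eqref{eq:soft} follows
from \eqref{eq:late}.

\step{Two directions improve the oscillation.}
Call a scale $\rho$ \emph{good} if
\begin{equation}\label{eq:good}
 \phi(x)\ge\max\{\xi_1\cdot x,\ \xi_2\cdot x\}-\theta\rho\qquad\text{on }B_\rho .
\end{equation}
Put $\varepsilon(\rho)=\max\{\rho^{-1/2},C(\log(r/\rho))^{-1/8}\}$. We claim that,
at a good scale,
\begin{equation}\label{eq:wedge}
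 u^+\bigl(\cdot,-C\varepsilon(\rho)\rho^2\bigr)\ge
 y_0:=u^+(0,-\rho^2)-\omega(\rho)-C\rho/r\qquad\text{on }B_{c_0\rho}.
\end{equation}

Write $\varepsilon=\varepsilon(\rho)$. By Lemma~\ref{lem:rate} and
\eqref{eq:lambda}, $\kappa_1\ge-\varepsilon H-C/(r\rho)$. Hence, for a suitable
constant $C$, the function $\tilde u=u^+-C|x|^2/(r\rho)$ satisfies
\begin{equation}\label{eq:almostconcave}
 D^2\tilde u\le2\varepsilon|\tilde u_t|\,\mathrm{Id}
\end{equation}
wherever $u^+$ is smooth with $|Du^+|\le1$. We transfer $\chi$ and $\cD$ to the
variable $x=c_0\rho z$, and consider the nonincreasing function
\[
 m(t)=\inf\{\chi(x):x\in\cD,\ \tilde u(x,t)<y_0\}.
\]
Suppose that $m(t)\le2$ for some $t\in[-\rho^2,-\rho^{3/2}]$, and let $\bar x$ be a
limit of a minimizing sequence. By \eqref{eq:good}, the $\theta\rho$-neighborhood
of the flat faces of $\cD$ lies in $G_\rho$, where $\tilde u\ge y_0$. Therefore
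$B_1(\bar x)\subset\cD$. There are two cases.

Suppose first that $u^+(\cdot,t+C_0+1)<0$ on $B_{1/2}(\bar x)$. Since $y_0>0$, we
then have $m(t+C_0+1)\le m(t)-c/\rho$.

Otherwise $u^+$ is smooth near $(\bar x,t)$, by Lemma~\ref{lem:smooth}, and
$\tilde u(\bar x,t)=y_0$. As $\tilde u_t<0$, there is a smooth function $s(x)$ near
$\bar x$ with $\tilde u(x,s(x))=y_0$. It satisfies $s\ge t=s(\bar x)$ on
$\{\chi\le m(t)\}$. Hence, at $\bar x$, we have $Ds=-\mu D\chi$ with $\mu\ge0$, and
$D^2s+\mu D^2\chi\ge0$ on $(D\chi)^\perp$. Using the direction $e$ in which $\chi$ is
concave, together with \eqref{eq:almostconcave}, we obtain
\[
 c\mu\rho^{-2}\le D^2s(e,e)=\frac{D^2\tilde u(e,e)}{|\tilde u_t|}\le2\varepsilon .
\]

Since $\varepsilon\rho\ge1$, in both cases there is $t'\in(t,t+C_0+1]$ with
\[
 m(t')\le m(t)-\frac{t'-t}{C\varepsilon\rho^2}.
\]
If \eqref{eq:wedge} failed with a large constant $C$, then by monotonicity $m$
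would fall below $\min_\cD\chi$ before the time $-\varepsilon\rho^2\le-\rho^{3/2}$.
This is absurd, so \eqref{eq:wedge} holds.

Now suppose that $K\rho$ is good, and put $\sigma=CK^2\varepsilon(K\rho)$. This is
less than $1$ when $\rho_0$ is large. By \eqref{eq:wedge} and
Lemma~\ref{lem:smooth}, $u^+$ is smooth on
$B_{c_0K\rho}\times[-K^2\rho^2,-\sigma\rho^2]$, with oscillation at most
$2\omega(K\rho)+CK\rho/r$. By \eqref{eq:interior}, this bound improves by a factor
$C/K$ on $B_{2\rho}\times[-\rho^2,-\sigma\rho^2]$. We fix $K$ to be a large power of
$5/4$. Then \eqref{eq:late} and $e^{-c/\sigma}\le C\sigma^{32}$ give
\begin{equation}\label{eq:recursion}
 \omega(\rho)\le\tfrac14\,\omega(K\rho)+C\rho^{-1/2}
 +C\bigl(\log(r/\rho)\bigr)^{-4}\qquad\text{if $K\rho$ is good}.
\end{equation}

\step{The two directions persist.}
For the indices $j$ with $8\rho_j\le r/\rho_0$, put
\[
 \rho_j=(5/4)^j\rho_0,\qquad \varrho_j=\rho_j/4,\qquad w_j=w(8\rho_j),\qquad
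 \omega_j=\omega(8\rho_j)+\rho_j^{-1/2},
\]
except that we set $\omega_0=2\omega_*$. Fix $\xi\in\{\xi_1,\xi_2\}$. Let
$x_0=\rho_0\xi$ and $x_1=\rho_1\xi$. For $j\ge1$, let $x_{j+1}$ maximize $\phi$ on
$B_{\varrho_j}(x_j)$. Then $|x_j|\le\rho_j$, and we claim that
\begin{equation}\label{eq:chain}
 \phi(x_j)\ge(1-C\omega_*)\rho_j,\qquad
 \phi(x_{j+1})-\phi(x_j)\ge(w_j-C\omega_j)\varrho_j .
\end{equation}
For $j=0$ this follows from \eqref{eq:directions} when $\rho_0$ is large. For
$j\ge1$, the first inequality follows by summing the earlier instances of the
second. By \eqref{eq:lip}, it implies that $B_{2\varrho_j}(x_j)\subset G_{8\rho_j}$.
Lemma~\ref{lem:retreat}, with $t_0=-(8\rho_j)^{3/2}$, then gives the second
inequality.

In the other direction, Lemma~\ref{lem:expand} with $t_0=-(8\rho_j)^2$ gives
\[
 \phi(x_{j+2})-\phi(x_j)\le w_j|x_{j+2}-x_j|+C\omega_j\rho_j .
\]
The vectors $v_j=(x_{j+1}-x_j)/\varrho_j$ have length at most one, and
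$w_{j+1}\ge w_j$. Comparing with \eqref{eq:chain}, we obtain
$|v_j+\frac54v_{j+1}|\ge\frac94-C(\omega_j+\omega_{j+1})$. Hence
$|v_{j+1}-v_j|^2\le C(\omega_j+\omega_{j+1})$. Since $v_0=\xi$, it follows that
\begin{equation}\label{eq:drift}
 |x_{J+1}/\rho_{J+1}-\xi|\le C\sum_{j\le J}\sqrt{\omega_j}.
\end{equation}

We now show by induction that $|x_j/\rho_j-\xi|\le\theta^2/8$, for both choices
of $\xi$. Suppose this holds for $j\le J$. Given $\rho\in[\rho_0,\theta\rho_J]$,
choose $j\le J$ with $\rho/\theta\le\rho_j\le2\rho/\theta$. For $x\in B_\rho$,
\eqref{eq:lip} and \eqref{eq:chain} give
\[
 \phi(x)\ge\xi\cdot x-\frac{\rho^2}{2\rho_j}
 -\Bigl(\frac{\theta^2}8+C\omega_*\Bigr)\rho_j\ge\xi\cdot x-\theta\rho ,
\]
provided $\omega_*$ is small. So all these scales are good. Consequently
\eqref{eq:recursion} holds at $\rho=8\rho_j$ for all $j\le J$, except for a bounded
number of final indices, to which \eqref{eq:soft} applies. Taking square roots,
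summing and absorbing, we find
\[
 \sum_{j\le J}\sqrt{\omega_j}\le C\sqrt{\omega_*}+\frac{C}{\log\rho_0}.
\]
For small $\omega_*$ and large $\rho_0$, \eqref{eq:drift} completes the induction.

All constants are now fixed. We have shown that every scale in $[\rho_0,\eta r]$ is
good, where $\eta>0$ does not depend on $k$. Iterating \eqref{eq:recursion} gives
\begin{equation}\label{eq:decay}
 \omega(\rho)\le C'\bigl(\rho^{-1/2}+(\log(r/\rho))^{-4}\bigr)
\end{equation}
on this range, with $C'$ independent of $k$.

\step{The limit at the scale $r$.}
Put $U^\pm_k(x,t)=u^\pm(rx,r^2t)$. On each sheet, $r^2H$ is a positive solution of a
linear parabolic equation whose coefficients, in these variables, are locally
bounded. By \eqref{eq:tight}, its integral along the axis over any compact
subinterval of $(-1/2,0)$ is at most $b_0$. By the Harnack inequality, $r^2H$ is
locally bounded on $\R^n\times(-\infty,0)$. The same then holds for
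$\partial_tU_k^\pm$ and, by \eqref{eq:basic}, for $D^2U_k^\pm$. Finally,
\eqref{eq:tight} bounds $U_k^\pm$ and $DU_k^\pm$ at $(0,-1/2)$.

A subsequence therefore converges to solutions $U^\pm$ of the heat equation with
\[
 \pm U^\pm_t\le0,\qquad \pm D^2U^\pm\le\gamma|U^\pm_t|\,\mathrm{Id}.
\]
Put $W=(U^+-U^-)/\pi$. On every ball $B_{\Lambda r}$, condition \eqref{eq:trapped}
holds with $t_*=-r^2/2$ and some $b$ independent of $k$. By \eqref{eq:crude}, a
further subsequence of $\phi(rx)/r$ converges locally uniformly to a function
$\Phi\ge0$ with $\Phi(0)=0$.

The pair $(W,\Phi)$ satisfies the hypotheses of Proposition~\ref{prop:eikonal}.
Indeed, \eqref{eq:ordered} gives (a), and shows that $U^\pm$ extend smoothly to
$t=0$ over $\{\Phi>0\}$. For (b), apply Lemma~\ref{lem:expand} with
$t_0=-\sigma r^2$, where $W(x,-\sigma)<a$. For (c), apply Lemma~\ref{lem:retreat}
with $\varrho=sr$ and $t_0=-\sigma r^2$, and let first $k\to\infty$ and then
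$\sigma\to0$.

Since the scale $\eta r$ is good, $\Phi$ is positive at the two points
$\pm\eta c_0\ell e_2$. It vanishes at their midpoint, so $\{\Phi>0\}$ is not a
half-space. By Proposition~\ref{prop:eikonal}, $W$ is constant. Therefore
$U^\pm_t=0$, and $U^\pm$ are parallel affine functions.

By \eqref{eq:wedge}, $u^+(0,-K^2\rho^2)-u^+(0,-\rho^2)\le\omega(K\rho)+C\rho/r$
whenever $K\rho$ is good. Sum this over $\rho=K^jR\le r/R$ and use
\eqref{eq:decay}. Letting $k\to\infty$ and then $R\to\infty$, we get
$U^+(0)\le\pi/2$. In the same way $U^-(0)\ge-\pi/2$.

Let $e'$ be the upward unit normal to the graph of $x\mapsto U^+(x/r)$. Since
$b_0>\pi/2$, for large $k$ the discs of radius $2r$ perpendicular to $e'$ at
$\pm b_0e'$ lie above the graph of $u^+(\cdot,-4r^2)$ and below the graph of
$u^-(\cdot,-4r^2)$, respectively. By \eqref{eq:conv}, the segment between them
lifts through $o$. Hence $(e',2r)$ is admissible, which contradicts the choice
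of $r$.
\end{proof}

\section{Applications to type II singularities}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
By Theorem~\ref{thm:main}, a model that is not of the form (ii) is convex and
noncollapsed. Its tangent flow at $-\infty$ is therefore a round sphere or
cylinder of multiplicity one \cite{Wang11,HK17}. By \cite[Theorem~1.2]{BL25},
every ancient flow with such a tangent flow is, up to a Euclidean factor, a
round sphere, an ancient oval, a bowl soliton, or one of the entire translators
of \cite{HIMW19}. Only the last two families move by translation. If a nonflat
product $\Gamma_t\times\R^{n-1}$ moves by translation, then $\Gamma_t$ is a Grim
Reaper.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
For $n=2$, the list in Corollary~\ref{cor:list} consists of the sphere, the
cylinder, the bowl soliton and the ancient oval. The cylinder is of the form
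(ii). If a model is compact and strictly convex, then a component of the original
surface becomes strictly convex. By \cite{Huisken84}, the model is then a round
sphere. This excludes the oval.
\end{proof}

\end{document}
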